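\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Bs}{\mathcal{B}}
\newcommand{\bZ}{\mathsf{Z}}
\newcommand{\bX}{\mathsf{X}}
\newcommand{\Hm}{H_{\min}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Explicit Highly Entangled Subspaces and\\
Quantum Decoupling with a Constant-Length Seed}
\author{Claude}
\date{Autonomous unpublished manuscript}

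\begin{document}
\maketitle

\begin{abstract}
Hayden, Leung and Winter (2006) showed that a random subspace of
$\C^d\otimes\C^d$ whose dimension is a small constant fraction of $d^2$
contains only states of nearly maximal entanglement. In the explicit
subspaces of comparable dimension that we know of, the guaranteed entanglement
is a constant. There is a similar gap for entropic uncertainty relations. A
constant number of random bases force an almost uniform outcome in the sense
of entropy rate, while the explicit bases of Fawzi, Hayden and Sen (2011) are
$\poly(\log d)$ in number.

We close both gaps. For every constant $\eps>0$ we give:
\begin{itemize}
\item An explicit subspace of $\C^d\otimes\C^d$, $d=2^n$, of dimension
$\Omega_\eps(d^2)$, in which every state has entanglement at least $(1-\eps)n$.
\item An explicit list of $O_\eps(1)$ bases on $n$ qubits in which every state
has average measurement entropy at least $(1-\eps)n$.
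\end{itemize}
Both follow from a list of $O_\eps(1)$ constant-depth Clifford circuits that
decouple the optimal number of qubits from arbitrary quantum side information,
up to $\eps n$ bits of relative entropy. The starting point is the linear
condenser that Li and Zhong built from dimension expanders. We show that, with
monotone expanders, a variant of it is secure against quantum side
information. The proof does not use the Polynomial Freiman--Ruzsa Theorem.
\end{abstract}

\section{Introduction}

Many extremal objects in quantum information theory are known only through
random constructions. A basic example is a large subspace that contains no
weakly entangled state.

\begin{definition}[Entangled subspace]
The \emph{entanglement} of a unit vector in $\C^d\otimes\C^d$ is the von
Neumann entropy of either reduced state, so it is at most $\log d$. A subspace
$V$ is \emph{$h$-entangled} if all its unit vectors have entanglement at least
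$h$. Its \emph{relative dimension} is $\dim V/d^2$.
\end{definition}

Hayden, Leung and Winter \cite{HLW06} proved that a random subspace of
relative dimension $\Theta((\alpha/\log d)^{2.5})$ is
$(\log d-\alpha-O(1))$-entangled. In particular, constant relative dimension
is compatible with entanglement $(1-\eps)\log d$. The maximally mixed state on
such a subspace has almost maximal entanglement of formation, although its
mutual information is bounded. Random subspaces also underlie the
counterexamples to additivity of \cite{HW08,Has09}.

Explicit examples are much weaker. The antisymmetric subspace has relative
dimension about $1/2$ and is only $1$-entangled \cite{GHP10}. Brannan and
Collins \cite{BC18} took up the problem of finding non-random examples and
constructed them from quantum groups. The entanglement they guarantee is of
order $\log(1/\text{relative dimension})$, which is again a constant when the
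relative dimension is constant. To our knowledge, no explicit family of
constant relative dimension was known to be $\Omega(\log d)$-entangled.

A second example concerns measurements.

\begin{definition}[Uncertainty relation]
Unitaries $U_1,\dots,U_L$ on $n$ qubits have \emph{uncertainty $h$} if, for
every state $\psi$, the Shannon entropy of measuring $U_i\psi$ in the
computational basis is at least $h$ on average over $i$.
\end{definition}

Two mutually unbiased bases have uncertainty $n/2$ \cite{MU88}, and adding
more mutually unbiased bases need not help \cite{BW07}. Wehner and Winter
\cite{WW10} asked whether a constant number of bases can have uncertainty
$(1-\eps)n$. Random bases do \cite{FHS13,ALPZ16}. Fawzi, Hayden and Sen
\cite{FHS13} also gave an explicit construction, building on Indyk
\cite{Ind07}. It uses seeded extractors, and so it needs $\poly(n)$ bases.

We approach both problems through decoupling, which is the quantum analogue of
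randomness extraction.

\begin{definition}[Decoupler]\label{def:dec}
Unitaries $U_1,\dots,U_L$ on an $n$-qubit register $Q$ form an
\emph{$\eps$-decoupler} if the following holds for every state $\rho_{QE}$ and
every integer $0\le \ell\le (n+\Hm(Q|E)_\rho)/2$. With $B$ the first $\ell$
qubits of $Q$,
\[
\frac1L\sum_{i=1}^L H(B|E)_{U_i\rho U_i^\dagger}\ \ge\ \ell-\eps n .
\]
\end{definition}

Here $E$ has arbitrary finite dimension. The quantity $\ell-H(B|E)$ is the
relative entropy between the state of $BE$ and the state in which $B$ is
maximally mixed and independent of $E$. The range of $\ell$ is optimal, since
$H(B|E)\le H(Q|E)+n-\ell$, and $H(Q|E)=\Hm(Q|E)$ for a product of EPR pairs
and maximally mixed qubits. The standard decoupling theorem \cite{DBWR14}
achieves small trace distance, but it uses a unitary $2$-design, which has
exponentially many elements. The question of shorter seeds is raised in
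\cite{BFW14,BFSS14}. For classical sources with quantum side information,
extractors with short seeds are known \cite{DPVR12,CW26}, but the seed length
grows with $n$.

Without quantum side information, a constant number of outputs suffices to
\emph{condense} a source \cite{BKSSW05,Raz05,Zuc07}. Li and Zhong \cite{LZ24}
found a linear condenser of this kind. It splits the source as $(x_1,x_2)$ and
outputs strings of the form $x_1+T(x_2)$, where $T$ ranges over a dimension
expander. Their analysis for general sources passes to subsets of the support
and applies the Polynomial Freiman--Ruzsa Theorem \cite{GGMT25}. Classical
side information can be fixed before running such an argument. Quantum side
information cannot.

\subsection{Our Results}

Throughout, $\eps\in(0,1)$ is a constant and $n$ is sufficiently large in
terms of $\eps$. A list of circuits or matrices is \emph{explicit} if it can
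be printed in time $\poly(n)$. Our first result is an explicit form of the
theorem of \cite{HLW06} at constant relative dimension.

\begin{theorem}\label{thm:sub}
There is a constant $s=s(\eps)$ and an explicit circuit for an isometry whose
image is a $(1-\eps)n$-entangled subspace of $\C^{2^n}\otimes\C^{2^n}$ of
relative dimension $4^{-s}$. The maximally mixed state on this subspace has
entanglement of formation at least $(1-\eps)n$ and mutual information at most
$2s$.
\end{theorem}

It follows from a decoupler whose size does not depend on $n$.

\begin{theorem}\label{thm:dec}
There is an explicit $\eps$-decoupler on $n$ qubits with at most
$2^{2^{\poly(1/\eps)}}$ unitaries. Each of them is a circuit of Hadamard, CNOT
and CZ gates whose depth depends only on $\eps$.
\end{theorem}

Gates may join any two qubits. We are not aware of an earlier proof that
$\eps$-decouplers of constant size exist, even non-explicitly. The decoupler
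also answers the explicit version of the question of Wehner and Winter, and it
gives locking of classical information \cite{DHLST04} with a key of constant
length.

\begin{theorem}\label{thm:unc}
There are $L=O_\eps(1)$ explicit constant-depth Clifford circuits
$U_1,\dots,U_L$ on $n$ qubits with uncertainty $(1-\eps)n$. Hence, if a
uniform $x\in\{0,1\}^n$ is encoded as $U_i^\dagger|x\rangle$ with a uniform
secret key $i\in[L]$, then no measurement reveals more than $\eps n$ bits of
mutual information about $x$.
\end{theorem}

The main ingredient is a linear condenser that tolerates quantum side
information. For classical sources it yields the following.

\begin{theorem}\label{thm:cl}
There are $L=O_\eps(1)$ explicit linear maps $M_1,\dots,M_L:\F_2^n\to\F_2^n$
with the following property. For every classical $X\in\F_2^n$ with quantum
side information $E$, and every $\ell\le\Hm(X|E)$, the first $\ell$ bits of
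$M_iX$ have entropy at least $\ell-\eps n$ given $E$, on average over $i$.
\end{theorem}

These results are weaker than the random constructions in two ways. Our error
is $\eps n$ bits of entropy, so we obtain neither entanglement $n-O(1)$ nor
closeness in trace distance. Also, our constants depend badly on $\eps$. We
add that Theorem~\ref{thm:unc} needs only classical side information, and it
can plausibly be derived as well by combining \cite{FHS13} with the nonlinear
condensers of \cite{Raz05,Zuc07}. Our proofs of the other three theorems need
the quantum analysis.

\subsection{Overview of the Techniques}

\paragraph{The condenser.}
We keep the operation $(x_1,x_2)\mapsto x_1+T(x_2)$ of \cite{LZ24}, and take
$T$ from the monotone expanders of Bourgain and Yehudayoff \cite{BY13}. Thus
$T$ moves coordinates without changing their order. We cut the source into
many blocks, place a few random blocks at the leaves of a binary tree, and
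apply the operation at each internal node.

In the analysis we first add some other random blocks to the side information
$W$. This makes the leaves almost independent, by the technique known as
correlation rounding \cite{RT12,BH13}. The entropy then essentially grows from
one level of the tree to the next, so at some level it barely grows. It
remains to understand two almost independent strings $S,S'$ for which
$S+T(S')$ has hardly more entropy than $S$.

\paragraph{Replacing additive combinatorics.}
Suppose first that $W$ is classical. Reveal $S$ one bit at a time, and record
which bits were predictable. If the entropy does not grow, then bit $j$ of $S$
is predictable exactly when the bit of $S'$ that is added to it is
predictable. Monotonicity lets us reveal both strings in a single order, and
expansion then forces all bits to be predictable together or unpredictable
together. This is an entropic form of the observation that monotone expanders
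are dimension expanders \cite{DS11}. The predictable case would give a
noticeable event on which the entire source has little entropy, and the
min-entropy assumption excludes this.

When $W$ is quantum, the statements ``bit $j$ is predictable'' correspond to
measurements that need not commute. We represent each of them by a
\emph{vector}, obtained by projecting in the Hilbert space of a purification.
Small conditional mutual information makes the vectors close along the edges
of the expander, by the theorem of Fawzi and Renner \cite{FR15}. An expander
satisfies a Poincar\'e inequality for vectors just as it does for numbers, so
they are all close to one vector. That vector plays the role of the event
above.

\paragraph{From condensing to decoupling.}
Unless the qubits are almost maximally entangled with the side information,
their values in the computational and Hadamard bases cannot both be known. We
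therefore read each leaf in a random one of these two bases. The output of the
condenser, computed coherently, is the key of a quantum one-time pad
\cite{AMTW00} on a small register. That register is then almost maximally
mixed. We add it to the side information and repeat, in the spirit of the
iteration in \cite{Ind07,FHS13}.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} fixes notation and states the results we cite.
Section~\ref{sec:cond} constructs the condenser and proves
Theorem~\ref{thm:cl}. Section~\ref{sec:dec} proves Theorem~\ref{thm:dec}, and
Section~\ref{sec:app} derives Theorems~\ref{thm:sub} and~\ref{thm:unc}.
Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, all systems are finite dimensional, and $|A|$ is the
number of qubits in a register $A$. A \emph{filter} is a Hermitian operator of
norm at most $1$.

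\subsection{Quantum Entropy}

We write $H(A|B)$ and $I(A:C|B)$ for conditional von Neumann entropy and
conditional mutual information. The min-entropy $\Hm(A|B)_\rho$ is the largest
$k$ such that $\rho_{AB}\le 2^{-k}I_A\otimes\sigma_B$ for some state
$\sigma_B$.

We use the following standard facts without comment; see \cite{Tom16}. They
are the chain rule, strong subadditivity, data processing, and the bounds
$-|A|\le\Hm(A|B)\le H(A|B)\le|A|$. Measuring $A$ in a basis does not decrease
$H(A|B)$. If $A$ is classical, then $2^{-\Hm(A|B)}$ is the best probability of
guessing $A$ from $B$.

\begin{lemma}\label{lem:min}
\emph{(i)} $\Hm(A|BE)\ge\Hm(AB|E)-|B|$.
\emph{(ii)} If $O$ is a filter on $E$ and $w=\tr(O\rho O)>0$, then
$\Hm(A|E)_{O\rho O/w}\ge\Hm(A|E)_\rho-\log(1/w)$.
\end{lemma}
\begin{proof}
For (i), write $I_B$ as $2^{|B|}$ times a state. For (ii), conjugate the
defining inequality by $O$ and use $\tr(O\sigma O)\le1$.
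\end{proof}

For a register $Q$, let $Q^{\bZ}$ and $Q^{\bX}$ be the outcomes of measuring
it in the computational basis and in the Hadamard basis.

\begin{theorem}[\cite{BCCRR10}]\label{thm:berta}
Every state on $QE$ satisfies $H(Q^{\bZ}|E)+H(Q^{\bX}|E)\ge|Q|+H(Q|E)$.
\end{theorem}

\begin{theorem}[\cite{FR15}]\label{thm:fr}
For every state $\rho_{ABC}$ there is a channel $\mathcal R$ from $B$ to $BC$
such that the fidelity $\|\sqrt{\rho_{ABC}}\sqrt{\mathcal R(\rho_{AB})}\|_1$
is at least $2^{-I(A:C|B)/2}$. In particular,
$\|\rho_{ABC}-\mathcal R(\rho_{AB})\|_1\le2\sqrt{I(A:C|B)}$.
\end{theorem}

\subsection{Bits, Strings and Side Information}

A \emph{bit} $x$ is the outcome of a Pauli observable, which we denote by
$Z_x=(-1)^x$. A \emph{string} is a list of commuting bits. The sum of two
commuting bits corresponds to the product of their observables.

\emph{Side information} $\A=(V,Y)$ consists of a register $V$ and a string $Y$
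on qubits outside $V$. We identify $\A$ with the algebra generated by the
operators on $V$ and the observables of $Y$. Whenever we write $H(x|\A)$, the
bit $x$ lives outside $V$ and commutes with $Y$, and the entropy refers to the
state obtained by measuring $x$ and $Y$. The same convention applies to
strings.

\subsection{Monotone Expanders}

A \emph{monotone map} on $[m]$ is a strictly increasing function
$\sigma:\dom\sigma\to[m]$ with $\dom\sigma\subseteq[m]$. It defines a linear
map $T_\sigma$ on $\F_2^m$ by $(T_\sigma x)_j=x_{\sigma(j)}$ for
$j\in\dom\sigma$, and $(T_\sigma x)_j=0$ otherwise.

\begin{theorem}[\cite{BY13}]\label{thm:by}
There are absolute constants $d_0$ and $\alpha_0>0$ such that, for every
sufficiently large $m$, there is an explicit set of at most $d_0$ monotone
maps on $[m]$ under which the images of any $J\subseteq[m]$ with $|J|\le m/2$
together cover at least $(1+\alpha_0)|J|$ points.
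\end{theorem}

Let $\Sigma$ consist of these maps, their inverses and the identity. The graph
with edges $\{j,\sigma(j)\}$ has bounded degree and edge expansion at least
$\alpha_0$. By Cheeger's inequality, applied in each coordinate, there is an
absolute constant $C_0$ such that any vectors $f_1,\dots,f_m$ in a Hilbert
space, with mean $\bar f$, satisfy
\begin{equation}\label{eq:poincare}
\sum_{j=1}^m\|f_j-\bar f\|^2\le
C_0\sum_{\sigma\in\Sigma}\ \sum_{j\in\dom\sigma}\|f_j-f_{\sigma(j)}\|^2 .
\end{equation}

\section{Linear Condenser with Quantum Side Information}\label{sec:cond}

The input consists of blocks $Q_1,\dots,Q_R$ of $m$ qubits each. We write
$Q_J$ for the blocks indexed by $J\subseteq[R]$. Let $\Bs$ be either
$\{\bZ\}$ or $\{\bZ,\bX\}$.

\begin{algorithm}[H]
\caption{The string $S_p$}\label{alg:cond}
\textbf{Input:} Blocks $Q_1,\dots,Q_R$, and a seed $p$ called a
\emph{plan}.\\
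\textbf{Output:} A string $S_p$ of $m$ bits.\\
\textbf{Sub-Routines and Parameters:} The set $\Sigma$ of monotone maps on
$[m]$, and the set $\Bs$ of bases.
\begin{enumerate}
\item A plan of level $0$ is a pair $(r,b)\in[R]\times\Bs$. It uses block $r$,
and its string is $Q_r^b$.
\item A plan of level $a+1$ is a triple $(p,q,\sigma)$, where $p$ and $q$ are
plans of level $a$ that use disjoint sets of blocks, and $\sigma\in\Sigma$. It
uses the blocks of both, and its string is $S_p+T_\sigma S_q$.
\end{enumerate}
\end{algorithm}

A plan of level $a$ is thus a binary tree with $2^a$ leaves. Its string is the
string of its leftmost leaf plus a linear function of the strings of the other
leaves. We write $Q_p$ for the blocks used by $p$. Random plans are always
uniform.

The condenser needs the blocks to stay unpredictable after any filter that is
not too unlikely to pass.

\begin{definition}\label{def:unp}
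A state $\rho$ on $EQ_1\cdots Q_R$ is \emph{$(c,\delta)$-unpredictable} if the
following holds for every $J\subseteq[R]$ with $|J|\le c$ and every filter $O$
on $EQ_J$ with $w=\tr(O\rho O)\ge2^{-m}$. In the state $O\rho O/w$,
\[
\E_{r\notin J,\ b\in\Bs}\ H(Q_r^b\mid EQ_J)\ge\delta m .
\]
\end{definition}

\begin{theorem}\label{thm:cond}
For all $\gamma,\delta\in(0,1)$ there are integers $A=\poly(1/(\gamma\delta))$,
$c=2^{O(A)}$ and $m_0$ with the following property. If $m\ge m_0$, $R\ge2c$,
and the state is $(c,\delta)$-unpredictable, then a random plan $p$ of level
$A$ satisfies $\E_p\,H(S_p|E)\ge(1-\gamma)m$.
\end{theorem}

\subsection{Some Useful Lemmas}

We first check that min-entropy implies unpredictability.

\begin{lemma}\label{lem:unp}
Let $k=\Hm(Q_{[R]}|E)$ and $R>c$. The state is $(c,\delta)$-unpredictable in
each of the following cases:
\begin{enumerate}
\item $\Bs=\{\bZ\}$ and $k-(c+1)m\ge\delta Rm$;
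\item $\Bs=\{\bZ,\bX\}$ and $Rm+k-(2c+1)m\ge2\delta Rm$.
\end{enumerate}
\end{lemma}
\begin{proof}
By subadditivity and Lemma~\ref{lem:min}, the filtered state satisfies
\[
\sum_{r\notin J}H(Q_r|EQ_J)\ge\Hm(Q_{[R]\setminus J}|EQ_J)\ge k-(c+1)m .
\]
In the first case, use $H(Q_r^{\bZ}|EQ_J)\ge H(Q_r|EQ_J)$. In the second case,
Theorem~\ref{thm:berta} shows that the sum of $H(Q_r^b|EQ_J)$ over $r\notin J$
and both bases is at least $(R-c)m+k-(c+1)m$. This sum has at most $2R$ terms.
\end{proof}

Now fix a purification $\Psi$ of the whole state, and write $\ip{g}$ for
$\ip{\Psi,g\Psi}$. We regard the ambient space as a real Hilbert space with
inner product $\re\ip{\cdot,\cdot}$. For side information $\A$, let $P_\A$ be
the orthogonal projection onto the real subspace
$\{g\Psi: g\in\A\text{ Hermitian}\}$.

\begin{definition}
The \emph{certainty vector} of a bit $x$ given $\A$ is
$u(x|\A)=Z_xP_\A(Z_x\Psi)$. We put $\chi(x|\A)=\|u(x|\A)\|^2$.
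\end{definition}

If $\A$ is classical, this vector is the random variable
$(-1)^x\,\E[(-1)^x|\A]$. It equals $1$ where $x$ is known and $0$ where $x$ is
uniform.

\begin{lemma}\label{lem:basic}
There is a filter $L\in\A$ with $P_\A(Z_x\Psi)=L\Psi$. Moreover:
\begin{enumerate}
\item $\chi(x|\A)=\re\ip{\Psi,u(x|\A)}=\max_g\,(2\ip{Z_xg}-\ip{g^2})$, where
$g$ ranges over Hermitian elements of $\A$, and $g=L$ attains the maximum.
\item $H(x|\A)\ge1-2\sqrt{\chi(x|\A)}$.
\item If $y$ is a bit in the string part of $\A$, or a sum of such bits, then
$u(x+y|\A)=u(x|\A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho_0,\rho_1$ be the subnormalized states of $\A$ for the two values of
$x$. Put $\tau=\rho_0+\rho_1$ and $\Delta=\rho_0-\rho_1$. Define
\[
L=\int_0^\infty e^{-t\tau/2}\,\Delta\,e^{-t\tau/2}\,dt ,
\]
which is the symmetric logarithmic derivative of estimation theory
\cite{Hel67}. Then $L\in\A$ and $(L\tau+\tau L)/2=\Delta$. Since
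$-\tau\le\Delta\le\tau$, we have $-I\le L\le I$. For Hermitian $g\in\A$,
\begin{equation}\label{eq:sld}
\ip{Z_xg}=\tr(\Delta g)=\re\ip{gL},
\end{equation}
which says that $L\Psi$ is the projection of $Z_x\Psi$.

Item 1 follows from $\|(Z_x-g)\Psi\|^2=1-2\ip{Z_xg}+\ip{g^2}$ and from
\eqref{eq:sld} with $g=L$.

For item 2, let $t=\|\Delta\|_1$. Taking $g=t\operatorname{sign}(\Delta)$ in
item 1 gives $\chi(x|\A)\ge t^2$. The best probability of guessing $x$ is
$(1+t)/2$, so $H(x|\A)\ge1-\log(1+t)\ge1-2t$.

For item 3, $Z_y$ is a central involution of $\A$. Hence it is an isometry
that maps the range of $P_\A$ onto itself, and so it commutes with $P_\A$. The
two factors $Z_y$ in $u(x+y|\A)$ then cancel.
\end{proof}

Side information that says little about a bit hardly moves its vector.

\begin{lemma}\label{lem:irr}
Let $\A'$ be obtained from $\A$ by adding registers or bits, and let
$\iota=H(x|\A)-H(x|\A')$. Then $\|u(x|\A')-u(x|\A)\|^2\le6\sqrt\iota$.
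\end{lemma}
\begin{proof}
The ranges of the two projections are nested, so the left side equals
$\chi(x|\A')-\chi(x|\A)$. Let $L'\in\A'$ be the filter given by
Lemma~\ref{lem:basic}.

By Theorem~\ref{thm:fr}, a channel $\mathcal R$ acting only on $\A$ takes the
measured state of $(x,\A)$ to within $2\sqrt\iota$ in trace norm of the
measured state of $(x,\A')$. We may assume that $\mathcal R$ first dephases
its classical input, so that $g=\mathcal R^*(L')$ lies in $\A$. The operator
$2Z_xL'-L'^2$ has norm at most $3$, and $\mathcal R^*(L'^2)\ge g^2$ by the
Kadison--Schwarz inequality. Therefore
\[
\chi(x|\A')\le2\ip{Z_xg}-\ip{\mathcal R^*(L'^2)}+6\sqrt\iota
\le\chi(x|\A)+6\sqrt\iota. \qedhere
\]
\end{proof}

The next lemma is where monotonicity is used. For a string $S$ and a register
$W$, write $u_j(S)=u(S_j\mid W,S_{<j})$.

\begin{lemma}\label{lem:edge}
Let $S,S'$ be $m$-bit strings on disjoint sets of qubits outside $W$, and let
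$\sigma$ be a monotone map. Put $Y=S+T_\sigma S'$ and
$Y'=S'+T_{\sigma^{-1}}S$. Then
\[
\frac1m\sum_{j\in\dom\sigma}\|u_j(S)-u_{\sigma(j)}(S')\|^2\le
\frac{24}{\sqrt m}\Bigl(\sqrt{I(Y:S'|W)}+\sqrt{I(Y':S|W)}
+2\sqrt{I(S:S'|W)}\Bigr).
\]
\end{lemma}
\begin{proof}
Fix $j\in\dom\sigma$ and let $\mathcal W_j=(W,S_{<j},S'_{<\sigma(j)})$. Since
$\sigma$ is increasing,
\[
(W,Y_{<j})\ \subseteq\ \mathcal W_j\ \subseteq\ (W,Y_{<j},S')=(W,S_{<j},S').
\]
Let $v_j=u(Y_j|\mathcal W_j)$. By item 3 of Lemma~\ref{lem:basic}, the bits
$Y_j$ and $S_j$ have the same certainty vector given $(W,S_{<j},S')$. Call it
$v_j^*$. Put
\[
\alpha_j=I(Y_j:S'\mid W,Y_{<j}),\qquad \beta_j=I(S_j:S'\mid W,S_{<j}).
\]
By the nesting of the projections and Lemma~\ref{lem:irr},
\[
\|v_j-v_j^*\|^2\le\|u_j(Y)-v_j^*\|^2\le6\sqrt{\alpha_j},\qquad
\|u_j(S)-v_j^*\|^2\le6\sqrt{\beta_j}.
\]
Thus $\|v_j-u_j(S)\|^2\le12(\sqrt{\alpha_j}+\sqrt{\beta_j})$.

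Now repeat the argument with $(S',S,\sigma^{-1},\sigma(j))$ in place of
$(S,S',\sigma,j)$. The bit $Y'_{\sigma(j)}$ equals $Y_j$, and the intermediate
side information is again $\mathcal W_j$. So the \emph{same} vector $v_j$
satisfies the corresponding bound with $u_{\sigma(j)}(S')$.

By the chain rule, $\sum_j\alpha_j\le I(Y:S'|W)$ and
$\sum_j\beta_j\le I(S:S'|W)$, and likewise for the second application. The
lemma follows from the triangle inequality and the concavity of the square
root.
\end{proof}

Finally, if a filter available to the observer produces the certainty vector,
then the bit can be predicted after that filter.

\begin{lemma}\label{lem:filter}
Let $O\in\A$ be a filter. Put $\varphi=O\Psi$, $w=\|\varphi\|^2$ and
$\eta=\|u(x|\A)-\varphi\|$. If $w>0$, then
$w\cdot H(x|\A)_{\varphi/\sqrt w}\le3\sqrt\eta$.
\end{lemma}
\begin{proof}
Write $Z=Z_x$ and $u=u(x|\A)=ZL\Psi$. Note that $Z$ commutes with $L$ and $O$.
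Apply \eqref{eq:sld} with $g=(LO+OL)/2$ to get
\[
2\re\ip{u,\varphi}=2\ip{Zg}=\ip{LOL}+\re\ip{OL^2}
=\ip{u,Ou}+\re\ip{\varphi,ZLu}.
\]
Since $\ip{u,Ou}\le\|u\|^2$, this gives
\[
\re\ip{\varphi,ZLu}\ge2\re\ip{u,\varphi}-\|u\|^2=w-\eta^2 .
\]
Replacing $u$ by $\varphi$ on the left costs at most $\eta$, and $\eta\le2$.
Hence $\ip{\varphi,ZL\varphi}\ge w-3\eta$.

So in the state $\varphi/\sqrt w$, the measurement $\{(I+L)/2,(I-L)/2\}$ on
$\A$ guesses $x$ with error probability $e\le3\eta/(2w)$. By Fano's
inequality, $H(x|\A)$ is at most the binary entropy of $e$, which is at most
$2\sqrt e$. Finally, $2w\sqrt e\le\sqrt{6w\eta}\le3\sqrt\eta$.
\end{proof}

\subsection{Analysis of the Condenser}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
We choose $A$ at the end. Put $K=2^A$ and $c=2AK^2+K+1$. All constants in
$O(\cdot)$ are absolute.

\paragraph{Step 1: making the blocks almost independent.}
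For $C\subseteq[R]$, define
\[
\kappa(C)=\frac1m\,\E_{G,G'}\,I(Q_G:Q_{G'}\mid EQ_C),
\]
where $G,G'$ are random disjoint $K$-subsets of $[R]\setminus C$. Let
$g(i)=\E\,H(Q_G|EQ_C)$, where $G$ and $C$ are random disjoint sets of sizes
$K$ and $iK$. Then
\[
|g(i)|\le Km,\qquad g(i)-g(i+1)=m\,\E_{|C|=iK}\,\kappa(C).
\]
So there is an $i<2AK$ with $\E_{|C|=iK}\,\kappa(C)\le1/A$. Fix this $i$.

In Steps 2--5 we fix a set $C$ of size $iK$, and we put
\[
W=EQ_C,\qquad\kappa=\kappa(C),\qquad\theta=1/A+\kappa .
\]
In these steps all plans avoid the blocks in $C$. By monotonicity of
conditional mutual information, random disjoint sets of at most $K$ blocks
each, and any strings read from them, have expected mutual information at most
$\kappa m$ given $W$.

\paragraph{Step 2: a level at which the entropy stalls.}
Let $h_a=\E_p\,H(S_p|W)/m$, where $p$ is a random plan of level $a$. These
numbers lie in $[0,1]$, so there is an $a<A$ with $h_{a+1}-h_a\le1/A$. Fix it.

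The string of a level-$A$ plan is the string $S$ of its leftmost level-$a$
subplan, plus a string $S^*$ read from the other blocks. Since
$H(S+S^*|W)\ge H(S|W,S^*)=H(S|W)-I(S:S^*|W)$, we get
\begin{equation}\label{eq:top}
h_A\ge h_a-\kappa .
\end{equation}

From now on, $(p,q)$ is a random pair of level-$a$ plans on disjoint blocks.
For random $\sigma\in\Sigma$ and $Y=S_p+T_\sigma S_q$,
\begin{equation}\label{eq:stall}
\E\,I(Y:S_q|W)=\E\bigl[H(Y|W)-H(S_p|W)+I(S_p:S_q|W)\bigr]\le\theta m .
\end{equation}

\paragraph{Step 3: all certainty vectors are close to one vector.}
Define $\varphi_q=\frac1m\sum_ju_j(S_q)$ and $w_q=\|\varphi_q\|^2$. Each
$u_j(S_q)$ has the form $Z_{(S_q)_j}L\Psi$, where $Z_{(S_q)_j}L$ is a product
of two commuting filters on $WQ_q$. Hence $\varphi_q=O_q\Psi$ for a filter
$O_q$ on $WQ_q$.

\begin{claim}\label{clm:global}
Let $\eta_j(p,q)=\|u((S_p)_j\mid WQ_q,(S_p)_{<j})-\varphi_q\|$. For random
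$j\in[m]$, we have $\E_{p,q,j}\,\eta_j(p,q)^2=O(\sqrt\theta)$.
\end{claim}
\begin{proof}
The triples $(p,q,\sigma)$ and $(q,p,\sigma^{-1})$ have the same distribution.
So Lemma~\ref{lem:edge}, \eqref{eq:stall} and concavity give, for each of the
$O(1)$ maps $\sigma\in\Sigma$,
\begin{equation}\label{eq:edges}
\E_{p,q}\ \frac1m\sum_{j\in\dom\sigma}\|u_j(S_p)-u_{\sigma(j)}(S_q)\|^2
=O(\sqrt\theta).
\end{equation}
The case of the identity map says that
$\E_{p,q,j}\|u_j(S_p)-u_j(S_q)\|^2=O(\sqrt\theta)$. By the triangle
inequality, \eqref{eq:edges} therefore remains true with $u_j(S_q)$ in place
of $u_j(S_p)$.

Now \eqref{eq:poincare} gives
$\E_{q,j}\|u_j(S_q)-\varphi_q\|^2=O(\sqrt\theta)$. Using the identity map once
more, we get $\E_{p,q,j}\|u_j(S_p)-\varphi_q\|^2=O(\sqrt\theta)$.

It remains to add $Q_q$ to the side information. We have
\[
\E\sum_jI((S_p)_j:Q_q\mid W,(S_p)_{<j})=\E\,I(S_p:Q_q|W)\le\kappa m .
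\]
By Lemma~\ref{lem:irr}, adding $Q_q$ moves $u_j(S_p)$ by $O(\sqrt\theta)$ in
expected squared norm.
\end{proof}

\paragraph{Step 4: this vector is short.}
Let $H_q(\cdot|\cdot)$ denote $w_q$ times the conditional entropy in the state
$\varphi_q/\sqrt{w_q}$, and let it be $0$ if $w_q=0$. The filter $O_q$ belongs
to the side information $(WQ_q,(S_p)_{<j})$ for every $j$. So the chain rule,
Lemma~\ref{lem:filter} and Claim~\ref{clm:global} give
\begin{equation}\label{eq:known}
\E_{p,q}\,H_q(S_p\mid WQ_q)\le3\,\E_{p,q}\sum_j\sqrt{\eta_j(p,q)}
=O(\theta^{1/8})\,m .
\end{equation}

Let $(r,b)$ be the leftmost leaf of $p$. Form a plan $\tilde p$ by replacing
this leaf with a random $(\tilde r,\tilde b)$, where block $\tilde r$ is
outside $C$ and is used by neither $p$ nor $q$. Then $(\tilde p,q)$ is
distributed as $(p,q)$. The strings $S_p$ and $S_{\tilde p}$ commute, and
$S_p+S_{\tilde p}=Q_r^b+Q_{\tilde r}^{\tilde b}$. Therefore
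\[
H_q(Q_r^b\mid WQ_qQ_{\tilde r})
\le H_q(Q_r^b+Q_{\tilde r}^{\tilde b}\mid WQ_q)
\le H_q(S_p\mid WQ_q)+H_q(S_{\tilde p}\mid WQ_q).
\]
By \eqref{eq:known}, the left side has expectation $O(\theta^{1/8})m$.

Let $J$ consist of $C$, the blocks of $q$, and $\tilde r$. Then $|J|\le c$,
and $O_q$ is a filter on $EQ_J$. Given $q$ and $\tilde r$, the pair $(r,b)$ is
uniform subject to $r\notin J$. So whenever $w_q\ge2^{-m}$, unpredictability
says that the left side has conditional expectation at least $\delta m\,w_q$.
We conclude that
\begin{equation}\label{eq:short}
\E_q\,w_q\le2^{-m}+O(\theta^{1/8})/\delta .
\end{equation}

\paragraph{Step 5: a short vector means high entropy.}
By item 1 of Lemma~\ref{lem:basic},
\[
\E_j\,\chi((S_q)_j\mid W,(S_q)_{<j})=\re\ip{\Psi,\varphi_q}\le\sqrt{w_q}.
\]
Item 2, the chain rule and concavity now give
$1-h_a\le2(\E_q\,w_q)^{1/4}$. Together with \eqref{eq:top} and
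\eqref{eq:short}, this yields
\begin{equation}\label{eq:final}
1-h_A\le\theta+2\bigl(2^{-m}+O(\theta^{1/8})/\delta\bigr)^{1/4}.
\end{equation}

\paragraph{Step 6: averaging over $C$.}
The right side of \eqref{eq:final} is increasing and concave in $\theta$, and
$\E_C\,\theta\le2/A$. So $\E_C\,h_A\ge1-\gamma$ for a suitable
$A=O(\gamma^{-32}\delta^{-8})$ and all sufficiently large $m$. A random
level-$A$ plan that avoids a random set $C$ is a uniform level-$A$ plan. Since
$H(S_p|E)\ge H(S_p|EQ_C)$, the theorem follows.
\end{proof}

\subsection{Classical Sources}\label{sec:params}

We use the following parameters here and in Section~\ref{sec:dec}. Put
$\gamma=\delta=\eps/16$, and let $A$ and $c$ be given by
Theorem~\ref{thm:cond}. Let $m$ be the largest even integer with
\begin{equation}\label{eq:m}
(2c+1)m\le\eps n/8 .
\end{equation}
For large $n$ we have $m\ge m_0$ and $n/m=O(c/\eps)$. The number of level-$A$
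plans on at most $n/m$ blocks is at most
$(2|\Sigma|n/m)^{2^A}=2^{2^{\poly(1/\eps)}}$.

\begin{proof}[Proof of Theorem~\ref{thm:cl}]
Cut $X$ into $R=\lfloor n/m\rfloor$ blocks and fewer than $m$ leftover bits,
and take $\Bs=\{\bZ\}$. The seed consists of independent level-$A$ plans
$p_0,p_1,\dots,p_R$. The output is the concatenation of their strings,
truncated to $n$ bits. It is linear in $X$.

Consider an index $t$ with $tm\le\ell-\eps n/2$, and fix
$p_0,\dots,p_{t-1}$. Add their strings and the leftover bits to $E$. By
Lemma~\ref{lem:min}, the blocks still have min-entropy at least
$\ell-tm-m\ge\eps n/2-m$. By \eqref{eq:m}, the first case of
Lemma~\ref{lem:unp} applies. So Theorem~\ref{thm:cond} shows that $S_{p_t}$
has expected entropy at least $(1-\gamma)m$ given $E$ and the earlier strings.

These strings lie within the first $\ell$ output bits and cover all but at
most $\eps n/2$ of them. By the chain rule, the expected entropy of the first
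$\ell$ bits given $E$ is at least $\ell-\gamma n-\eps n/2\ge\ell-\eps n$.
\end{proof}

\section{Decoupler with a Constant-Length Seed}\label{sec:dec}

Keep the parameters of Section~\ref{sec:params}, and take
$\Bs=\{\bZ,\bX\}$. For $s\in\F_2^m$, let $P_s$ be the Pauli operator on $m/2$
qubits that first applies a bit flip to each qubit $j$ with $s_j=1$, and then
a phase flip to each qubit $j$ with $s_{m/2+j}=1$.

\begin{algorithm}[H]
\caption{The decoupling circuit}\label{alg:dec}
\textbf{Input:} A register $Q$ of $n$ qubits, all initially \emph{active}.\\
\textbf{Output:} The same register. Its initial segments are
$B_0,B_1,\dots$, in this order.\\
\textbf{Sub-Routines and Parameters:} Algorithm~\ref{alg:cond}, with one
independent plan of level $A$ per round.

\medskip
For $t=0,1,\dots$ do the following.
\begin{enumerate}
\item Let $B_t$ be the first $m/2$ active qubits, and make them inactive.
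\item Cut the active qubits into $R$ blocks of $m$ qubits and fewer than $m$
leftover qubits. If $R<2c$, stop.
\item Choose a plan $p$ on these blocks. Apply Hadamard gates to each block
that $p$ reads in the basis $\bX$.
\item Apply $P_s$ to $B_t$, controlled coherently on $S_p=s$.
\end{enumerate}
\end{algorithm}

After step 3, each bit of $S_p$ is a parity of at most $2^A$ qubits in the
computational basis. Each qubit occurs in at most one such parity, because
monotone maps are injective. So step 4 is a circuit of CNOT and CZ gates of
depth $O(2^A)$. There are $O(c/\eps)$ rounds. Hence the total depth depends
only on $\eps$, and there are $2^{2^{\poly(1/\eps)}}$ seeds.

\begin{lemma}\label{lem:pad}
Let $S$ be an $m$-bit string on qubits outside $BE$, where $|B|=m/2$. Apply
$P_s$ to $B$, controlled on $S=s$. Then the value of $m/2-H(B|E)$ afterwards
is at most the value of $m-H(S|BE)$ beforehand.
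\end{lemma}
\begin{proof}
The new state of $BE$ is unchanged if $S$ is measured first. Write $\pi$ for a
maximally mixed state. Then $m-H(S|BE)$ is the relative entropy
$D(\rho_{SBE}\,\|\,\pi_S\otimes\rho_{BE})$.

Apply the controlled Pauli operator to both arguments and discard $S$. The
first argument becomes the new state of $BE$. The second becomes
$\pi_B\otimes\rho_E$, since a uniformly random Pauli operator completely
depolarizes $B$. The claim follows from data processing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Let $k=\Hm(Q|E)$ and $\ell\le(n+k)/2$. Call round $t$ \emph{early} if
$tm/2\le\ell-\eps n/4$. Consider an early round, and fix the plans of the
previous rounds.

Let $E'$ consist of $E$, the registers $B_0,\dots,B_t$, and the leftover
qubits of round $t$. A unitary on the active qubits preserves their
min-entropy. By Lemma~\ref{lem:min}, moving one qubit into the side
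information lowers that min-entropy by at most $1$, and it lowers the number
of remaining qubits by $1$. At most $tm/2+3m/2$ qubits have been moved. So
just before step 3,
\[
Rm+\Hm(Q_{[R]}|E')\ \ge\ n+k-tm-3m\ \ge\ \eps n/2-3m\ \ge\ \eps n/4 .
\]
The left side is at most $2Rm$, so \eqref{eq:m} gives $R\ge2c+1$. Thus the
algorithm does not stop in an early round. Also,
$\eps n/4-(2c+1)m\ge\eps n/8\ge2\delta Rm$, so the second case of
Lemma~\ref{lem:unp} applies.

By Theorem~\ref{thm:cond} and strong subadditivity,
\[
\E_p\,H(S_p\mid EB_0\cdots B_t)\ge\E_p\,H(S_p|E')\ge(1-\gamma)m .
\]
By Lemma~\ref{lem:pad}, after the round we have
\[
\E_p\,H(B_t\mid EB_0\cdots B_{t-1})\ge m/2-\gamma m .
\]
Later rounds do not touch these registers.

The registers of the early rounds lie within the first $\ell$ qubits and cover
all but at most $\eps n/4$ of them. Each uncovered qubit has conditional
entropy at least $-1$. By the chain rule, the first $\ell$ qubits $B$ satisfy
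\[
\E\,H(B|E)\ge\ell-2\gamma n-2\cdot\eps n/4\ge\ell-\eps n .
\]
The circuit depends on neither $k$ nor $\ell$, so the proof is complete.
\end{proof}

\section{Entangled Subspaces and Uncertainty Relations}\label{sec:app}

In this section $E$ is trivial, so every state has min-entropy at least $0$
and Definition~\ref{def:dec} applies with $\ell=\lfloor n/2\rfloor$.

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Choose $s=s(\eps)$ so that the $(\eps/4)$-decouplers of Theorem~\ref{thm:dec}
have at most $2^s$ unitaries. Let $U_1,\dots,U_L$ be the one on $2(n-s)$
qubits. Consider the isometry
\[
\psi\ \longmapsto\ \frac1{\sqrt L}\sum_{i=1}^L|i\rangle|i\rangle\otimes U_i\psi ,
\]
where each copy of $i$ is stored in $s$ qubits. Give each party one copy of
$i$ and one half of $U_i\psi$. The image has dimension $4^{n-s}$.

Let $\rho_i$ be the state of the first half of $U_i\psi$. The first party's
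reduced state is $\frac1L\sum_i|i\rangle\langle i|\otimes\rho_i$. For large
$n$, its entropy is
\[
\log L+\frac1L\sum_iH(\rho_i)\ge(n-s)-\frac{\eps}{4}\cdot2n\ge(1-\eps)n .
\]

Every pure state in a decomposition of the maximally mixed state on the image
lies in the image. This gives the bound on the entanglement of formation. That
state has entropy $2(n-s)$, and each of its marginals has entropy at most $n$.
So its mutual information is at most $2s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unc}]
Put $n_0=n$ and $n_{t+1}=\lceil n_t/2\rceil$. In stage $t$, apply an
independent random element of an $(\eps/6)$-decoupler to the last $n_t$
qubits. Stop as soon as $n_t\le\eps n/2$. There are $O(\log(1/\eps))$ stages,
so this gives $O_\eps(1)$ circuits of constant depth.

The first $\lfloor n_t/2\rfloor$ qubits of stage $t$ are not touched again, so
we may measure them right after that stage. Fix the seeds and outcomes of the
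earlier stages. The last $n_t$ qubits are then in a state that is independent
of the new seed. Measuring does not decrease entropy, so the new outcome has
expected entropy at least $\lfloor n_t/2\rfloor-\eps n_t/6$. For large $n$ we
have $\sum_tn_t\le3n$. By the chain rule, the average entropy of the whole
outcome is at least $n-\eps n/2-\eps n/2$.

The locking statement follows by the argument of \cite{DHLST04}. Refine the
measurement so that each outcome $y$ corresponds to a multiple of the
projection on a unit vector $\psi_y$. Given $y$, the pair $(i,x)$ has
probability $|\langle x|U_i\psi_y\rangle|^2/L$. Hence
$H(x|y,i)\ge(1-\eps)n$, and $I(x:y)\le n-H(x|y,i)\le\eps n$.
\end{proof}

\section{Open Problems}\label{sec:open}

The most immediate problem is to reduce the number of unitaries from doubly
exponential in $\poly(1/\eps)$ to $\poly(1/\eps)$. A harder one is to replace
the error $\eps n$ by $O(1)$ in Theorem~\ref{thm:sub}, even at relative
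dimension $1/\poly(n)$, which would match \cite{HLW06} in that range too.
Finally, our proof relies on the order structure of monotone expanders. We do
not know whether the condenser of \cite{LZ24} tolerates quantum side
information when it is built from an arbitrary dimension expander.

\begin{thebibliography}{BCCRR10}
\small
\bibitem[ALPZ16]{ALPZ16} R. Adamczak, R. Lata{\l}a, Z. Pucha{\l}a and
K. \.{Z}yczkowski. Asymptotic entropic uncertainty relations.
\emph{J. Math. Phys.}, 2016.
\bibitem[AMTW00]{AMTW00} A. Ambainis, M. Mosca, A. Tapp and R. de Wolf.
Private quantum channels. \emph{FOCS}, 2000.
\bibitem[BC18]{BC18} M. Brannan and B. Collins. Highly entangled, non-random
subspaces of tensor products from quantum groups.
\emph{Comm. Math. Phys.}, 2018.
\bibitem[BCCRR10]{BCCRR10} M. Berta, M. Christandl, R. Colbeck, J. Renes and
R. Renner. The uncertainty principle in the presence of quantum memory.
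\emph{Nature Physics}, 2010.
\bibitem[BFSS14]{BFSS14} M. Berta, O. Fawzi, V. Scholz and O. Szehr.
Variations on classical and quantum extractors. \emph{ISIT}, 2014.
\bibitem[BFW14]{BFW14} M. Berta, O. Fawzi and S. Wehner. Quantum to classical
randomness extractors. \emph{IEEE Trans. Inform. Theory}, 2014.
\bibitem[BH13]{BH13} F. Brand\~ao and A. Harrow. Product-state approximations
to quantum ground states. \emph{STOC}, 2013.
\bibitem[BKSSW05]{BKSSW05} B. Barak, G. Kindler, R. Shaltiel, B. Sudakov and
A. Wigderson. Simulating independence: new constructions of condensers, Ramsey
graphs, dispersers, and extractors. \emph{STOC}, 2005.
\bibitem[BW07]{BW07} M. Ballester and S. Wehner. Entropic uncertainty
relations and locking: tight bounds for mutually unbiased bases.
\emph{Phys. Rev. A}, 2007.
\bibitem[BY13]{BY13} J. Bourgain and A. Yehudayoff. Expansion in
$\mathrm{SL}_2(\mathbb R)$ and monotone expanders.
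\emph{Geom. Funct. Anal.}, 2013.
\bibitem[CW26]{CW26} K. Cheng and R. Wu. Matrix samplers and quantum-proof
extractors: their correspondence and almost-optimal constructions.
arXiv:2610.37122, 2026.
\bibitem[DBWR14]{DBWR14} F. Dupuis, M. Berta, J. Wullschleger and R. Renner.
One-shot decoupling. \emph{Comm. Math. Phys.}, 2014.
\bibitem[DHLST04]{DHLST04} D. DiVincenzo, M. Horodecki, D. Leung, J. Smolin
and B. Terhal. Locking classical correlations in quantum states.
\emph{Phys. Rev. Lett.}, 2004.
\bibitem[DPVR12]{DPVR12} A. De, C. Portmann, T. Vidick and R. Renner.
Trevisan's extractor in the presence of quantum side information.
\emph{SIAM J. Comput.}, 2012.
\bibitem[DS11]{DS11} Z. Dvir and A. Shpilka. Towards dimension expanders over
finite fields. \emph{Combinatorica}, 2011.
\bibitem[FHS13]{FHS13} O. Fawzi, P. Hayden and P. Sen. From low-distortion
norm embeddings to explicit uncertainty relations and efficient information
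locking. \emph{J. ACM}, 2013. Preliminary version in \emph{STOC}, 2011.
\bibitem[FR15]{FR15} O. Fawzi and R. Renner. Quantum conditional mutual
information and approximate Markov chains. \emph{Comm. Math. Phys.}, 2015.
\bibitem[GGMT25]{GGMT25} W. T. Gowers, B. Green, F. Manners and T. Tao. On a
conjecture of Marton. \emph{Ann. of Math.}, 2025.
\bibitem[GHP10]{GHP10} A. Grudka, M. Horodecki and {\L}. Pankowski.
Constructive counterexamples to the additivity of the minimum output R\'enyi
entropy of quantum channels for all $p>2$. \emph{J. Phys. A}, 2010.
\bibitem[Has09]{Has09} M. Hastings. Superadditivity of communication capacity
using entangled inputs. \emph{Nature Physics}, 2009.
\bibitem[Hel67]{Hel67} C. Helstrom. Minimum mean-squared error of estimates in
quantum statistics. \emph{Phys. Lett. A}, 1967.
\bibitem[HLW06]{HLW06} P. Hayden, D. Leung and A. Winter. Aspects of generic
entanglement. \emph{Comm. Math. Phys.}, 2006.
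\bibitem[HW08]{HW08} P. Hayden and A. Winter. Counterexamples to the maximal
$p$-norm multiplicativity conjecture for all $p>1$.
\emph{Comm. Math. Phys.}, 2008.
\bibitem[Ind07]{Ind07} P. Indyk. Uncertainty principles, extractors, and
explicit embeddings of $\ell_2$ into $\ell_1$. \emph{STOC}, 2007.
\bibitem[LZ24]{LZ24} X. Li and Y. Zhong. Explicit directional affine
extractors and improved hardness for linear branching programs.
\emph{CCC}, 2024.
\bibitem[MU88]{MU88} H. Maassen and J. Uffink. Generalized entropic
uncertainty relations. \emph{Phys. Rev. Lett.}, 1988.
\bibitem[Raz05]{Raz05} R. Raz. Extractors with weak random seeds.
\emph{STOC}, 2005.
\bibitem[RT12]{RT12} P. Raghavendra and N. Tan. Approximating CSPs with global
cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.
\bibitem[Tom16]{Tom16} M. Tomamichel. \emph{Quantum Information Processing
with Finite Resources}. Springer, 2016.
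\bibitem[WW10]{WW10} S. Wehner and A. Winter. Entropic uncertainty
relations---a survey. \emph{New J. Phys.}, 2010.
\bibitem[Zuc07]{Zuc07} D. Zuckerman. Linear degree extractors and the
inapproximability of Max Clique and Chromatic Number.
\emph{Theory of Computing}, 2007.
\end{thebibliography}

\end{document}
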